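\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{\bf Failure of Unique Continuation for\\
Nonlinear Schr\"odinger Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We show that in every dimension $n\ge2$ the cubic Schr\"odinger
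equation, focusing or defocusing, has nonzero smooth solutions of
finite energy on $\R^n$ which vanish in a given ball throughout a
given bounded time interval. The same holds for every real gauge
invariant polynomial nonlinearity. No such solution exists for the
linear equation or in dimension one. A global Carleman estimate and
duality show that a ball can be shielded from outside sources by two
controls, an incoming wave and a force in a thin shell. The force is
then supplied by the nonlinearity, through collisions of wave packets
that pass by the ball.
\end{abstract}

\bigskip
\noindent{\bf 2020 Mathematics Subject Classification}. Primary 35B60;
Secondary 35Q55, 93B05, 93B07.

\bigskip
\noindent{\bf Key Words}. Nonlinear Schr\"odinger equations, unique
continuation, observability, Carleman estimate, resonant interaction.

\section{Introduction}

Let $n\ge2$ and $T>0$. We write $B_r=\{x\in\R^n:|x|<r\}$,
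$\jx=(1+|x|^2)^{1/2}$ and $P=i\partial_t+\Delta$. Function spaces in
$x$ are taken over $\R^n$ unless a set is indicated,
$H^\infty=\bigcap_sH^s$, and $L^s\mathcal B$ stands for
$L^s(\R_t;\mathcal B)$. The \emph{time spectrum} $\spec u$ of a
tempered distribution $u$ is the support in $\omega$ of
$\int e^{i\omega t}u\,dt$. With this convention $i\partial_t$ acts as
multiplication by $\omega$.

Fix real numbers $\kappa_1,\dots,\kappa_M$, not all zero. We are
concerned with the equation
\begin{equation}\label{nls}
iu_t+\Delta u=F(u)\quad\text{in }(-T,T)\times\R^n,
\qquad F(u)=\sum_{l=1}^M\kappa_l|u|^{2l}u .
\end{equation}
The letters $C$ and $c$ denote positive constants that depend only on
$n$, $T$ and $F$.

\begin{definition}
Equation \eqref{nls} has the \emph{unique continuation property from
$B_r$} if $u=0$ is its only solution in $C^\infty([-T,T];H^\infty)$
that vanishes in $(-T,T)\times B_r$.
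\end{definition}

The linear equation has this property by Holmgren's theorem. We shall
prove that \eqref{nls} never has it. The proof rests on the linear
control problem
\begin{equation}\label{ctrl}
Pw=f+g\quad\text{in }\R^{1+n},\qquad w=0\quad\text{in }\R\times B_\rho .
\end{equation}
Here $f$ is a given source that vanishes in $\R\times B_{\rho+h}$.
There are two controls. The first is the state of $w$ at $t=-\infty$,
which is left free. The second is the force $g$, supported in the shell
$\rho\le|x|\le\rho+h$.

To describe the dual problem, for $p\in\Z$ let $\mathscr G_p(r)$ be the
space of Schwartz functions $G$ on $\R^{1+n}$ that are supported in
$\R\times B_r$ and satisfy $\spec G\subset[p-2,p+2]$. The backward
equation
\begin{equation}\label{adj}
Pz=G\quad\text{in }\R^{1+n},\qquad z(+\infty)=0
\end{equation}
has the solution $z$ and the far field $z_-$ given by
\[
z(t)=i\int_t^\infty e^{i(t-s)\Delta}G(s)\,ds,\qquad
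z_-=\int_\R e^{-is\Delta}G(s)\,ds .
\]
They satisfy the following observability estimate.

\begin{theorem}\label{th-obs}
There is $h_0\in(0,1/2)$ such that, if $0<h\le h_0$,
$1\le\rho\le2-h$, $|p|>h^{-10}$ and $G\in\mathscr G_p(\rho+h/2)$, then
\begin{equation}\label{obs}
\sup_{t\in\R}\|z(t)\|_{L^2(|x|>\rho+h)}
\le Ch^{-1/2}\Big(\|z_-\|_{L^2}+e^{-|p|^{1/10}}\|G\|_{L^2L^2}\Big).
\end{equation}
\end{theorem}

Next we introduce the spaces for \eqref{ctrl}. Fix a real even
$\beta\in C_c^\infty(-1,1)$ with $\sum_{p\in\Z}\beta(\omega-p)=1$, and
put
\[
\Pi_p=\beta(i\partial_t-p),\qquad \varpi(p)=e^{\log^2(e+|p|)},\qquad
q=\frac{6n}{3n-4},
\]
\[
X_0=L^\infty H^{2n}\cap L^3W^{2n,q},\qquad Y_0=L^1H^{2n}.
\]
Let $X\subset X_0$ and $Y\subset Y_0$ be the Banach spaces with norms
\[
\|u\|_X=\sum_{p\in\Z}\varpi(p)\|\Pi_pu\|_{X_0},\qquad
\|f\|_Y=\sum_{p\in\Z}\varpi(p)\|\Pi_pf\|_{Y_0}.
\]
The low frequencies of a source are measured by the seminorm
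\[
[f]_h=\max_{|p|\le h^{-10}}\big\|e^{h^{10}\Delta}\Pi_pf\big\|_{L^1L^2}.
\]
Theorem \ref{th-obs} leads to a solution of \eqref{ctrl} in which the
force is needed essentially for these frequencies only.

\begin{theorem}\label{th-ctrl}
Let $0<h\le h_0$ and $1\le\rho\le2-h$. There are complex linear maps
$E$ and $R$ from $\{f\in Y:f=0\text{ in }\R\times B_{\rho+h}\}$ to $X$
with the following properties.
\begin{enumerate}
\item[\rm(i)] $w=Ef$ and $g=Rf$ satisfy \eqref{ctrl}, and $Rf$ is
supported in $\rho\le|x|\le\rho+h$.
\item[\rm(ii)] The time spectra of $Ef$ and $Rf$ lie in
$\spec f+[-3,3]$.
\item[\rm(iii)] $\|Ef\|_X\le h^{-C}\|f\|_Y$ and
$\|Rf\|_X\le e^{C\log^2h}[f]_h+Ce^{-1/(2h)}\|f\|_Y$.
\end{enumerate}
\end{theorem}

With this tool we obtain our main result.

\begin{theorem}\label{th-main}
Let $n\ge2$ and let $F\ne0$ be as in \eqref{nls}. For all
$T,r,s,\varepsilon>0$, equation \eqref{nls} has a solution
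$u\in C^\infty([-T,T];H^\infty)$ such that
\[
u=0\ \text{ in }[-T,T]\times B_r,\qquad
0<\|u(t)\|_{H^s}<\varepsilon\ \text{ for all }t\in[-T,T].
\]
In particular, \eqref{nls} does not have the unique continuation
property from any ball.
\end{theorem}

\begin{remark}
If an obstacle is placed inside $B_r$, then $u$ solves the exterior
problem with zero Dirichlet data and zero Neumann data at once. Thus
observing the whole boundary of the obstacle during $[-T,T]$ does not
distinguish $u$ from $0$. Note also that $Pu=Vu$ with the smooth and
\emph{real} potential $V=\sum_l\kappa_l|u|^{2l}$.
\end{remark}

Unique continuation for \eqref{nls} has been studied for its own sake,
and also because proofs of stabilization require it. It appears as a
hypothesis in \cite{DGL}; see the survey \cite{Laurent}. As far as we
know, its validity from an arbitrary ball in dimension $n\ge2$ was
undecided for every $F\ne0$. The earlier work follows four lines.

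The first line regards $V$ as a bounded potential and applies Carleman
estimates \cite{Isakov}. These require pseudoconvexity. In dimension
one this is no restriction, and unique continuation holds; see also
\cite{Zhang} for the cubic equation. For $n\ge2$ the method lets zeros
spread into a ball, but not out of it.

The second line uses information at spatial infinity. A solution is
zero if it has compact support during an interval of time
\cite{Bourgain}, or if at two different times it vanishes outside a
suitable cone \cite{KPV} or in a half-space \cite{IK}.

The third line assumes that $V$ is very regular in time, either
analytic \cite{RZ,Tataru} or of Gevrey class $2$ \cite{FLL}. For
nonlinear equations on compact manifolds, such regularity can be derived
from the geometric control condition \cite{Loyola}. A ball in $\R^n$
does not satisfy that condition.

The fourth line, which is the closest to Theorem \ref{th-main},
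consists of counterexamples. In \cite{AB,LZ} one constructs $u$ first,
and then defines a smooth complex potential by dividing by $u$.
M\'etivier \cite{Metivier} showed that Holmgren's theorem fails for
some analytic nonlinear Cauchy problems designed for that purpose.
These constructions do not allow one to prescribe the relation
$V=\pm|u|^2$, under which the potential is even smaller than the
solution near the zero set.

Our starting point is the scheme used by L\"u \cite{Lu} to control
stochastic Schr\"odinger equations. There a pointwise weighted identity
gives a global Carleman estimate for the backward equation, and an
energy estimate turns it into an observability estimate. The term that
cannot be absorbed is kept on the right-hand side, and duality converts
it into a second, internal control. Theorems \ref{th-obs} and
\ref{th-ctrl} follow this scheme. Equation \eqref{nls} has no internal
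control, so we make the nonlinearity act as one. Three fast wave packets
that meet near the ball, without entering it, produce an approximate
point source of any prescribed small strength. Finitely many such
collisions reproduce the force up to a small error. Theorem
\ref{th-ctrl} trades that error for a smaller force in a shell closer to
the ball, and the procedure is repeated in infinitely many shells. The
packets of each shell cross all the outer shells, so all the shells must
be treated together, by one fixed point argument.

Several other ideas are borrowed. Carleman weights that are constant
near infinity are combined with a Morawetz multiplier in \cite{Datchev},
and the improved recovery of near fields from far fields at high
frequency is studied in \cite{Isakov2}. Wave interactions serve as
artificial point sources in \cite{KLU}, and a nonlinearity generates
missing control directions in \cite{AS}. Cancelling an error by
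products of fast oscillations is the principle of convex integration
\cite{DS}; for rough solutions of \eqref{nls} see \cite{Christ}. The
resonance that we use for the cubic equation is a tilted version of the
one in \cite{GT}.

\section{Some preliminaries}

Fix a real $\tilde\beta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$,
and put $\tilde\Pi_p=\tilde\beta(i\partial_t-p)$. The operators $\Pi_p$
and $\tilde\Pi_p$ are convolutions in $t$. Hence they are bounded on
each $L^s\mathcal B$ uniformly in $p$, they preserve vanishing in
$\R\times B_r$, and they commute with the right inverse
\[
Df(t)=-i\int_{-\infty}^te^{i(t-s)\Delta}f(s)\,ds
\]
of $P$. Compact time spectra add under multiplication, and
$\spec\bar u=-\spec u$. If
$\spec u\subset[\omega_0-\Omega,\omega_0+\Omega]$ with $\Omega\ge1$,
and $1\le s\le s'\le\infty$, then Bernstein's inequalities give
\begin{equation}\label{bern}
\|(i\partial_t-\omega_0)u\|_{L^s\mathcal B}+\|u\|_{L^{s'}\mathcal B}
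\le C\Omega\|u\|_{L^s\mathcal B}.
\end{equation}
Since $\frac23+\frac nq=\frac n2$, the Strichartz estimates
\cite[Chapter 2]{Cazenave} give
\begin{equation}\label{str}
\|e^{it\Delta}\varphi\|_{X_0}\le C\|\varphi\|_{H^{2n}},\qquad
\|Df\|_{X_0}\le C\|f\|_{Y_0}.
\end{equation}
Fix also a function $\chi=\chi(t)$ of Gevrey class $2$, supported in
$(-T-1,T+1)$ and equal to $1$ on $[-T,T]$.

\begin{lemma}\label{lm-alg}
The space $X$ is continuously embedded in $C_b^N(\R;H^{2n})$ for every
$N$, and conjugation is an isometry of $X$. Moreover,
\[
\|uv\|_X\le C\|u\|_X\|v\|_X,\quad
\|uvw\|_Y\le C\|u\|_X\|v\|_X\|w\|_X,\quad
\|\chi u\|_Y\le C\|u\|_X .
\]
If $\spec u\subset[-\Omega,\Omega]$ with $\Omega\ge2$, then
$\|u\|_X\le e^{C\log^2\Omega}\|u\|_{X_0}$ and
$\|u\|_Y\le e^{C\log^2\Omega}\|u\|_{Y_0}$.
\end{lemma}

\begin{proof}
The first and last assertions follow from \eqref{bern} and the
definitions. When at most $2n$ derivatives fall on a product, all
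factors but one receive at most $n$ of them. We have
$H^n\subset L^\infty$, $W^{n,q}\subset L^{3n}$ and
$\frac1q+\frac2{3n}=\frac12$. This gives the two product estimates for
$X_0$ and $Y_0$. The function $\log^2(e+x)$ is positive, increasing and
concave on $[0,\infty)$, so $\varpi(p+p')\le\varpi(p)\varpi(p')$.
Decomposing each factor as $\sum_p\Pi_pu$ and adding the spectra, we
obtain the product estimates for $X$ and $Y$. The same argument applies
to $\chi u$, because $\|\Pi_p\chi\|_{L^1(\R)}\le Ce^{-c|p|^{1/2}}$.
\end{proof}

\begin{lemma}\label{lm-semi}
Let $0<h\le1/2$ and $f\in L^1L^2$.
\begin{enumerate}
\item[\rm(i)] If $\spec f$ does not meet $[-2h^{-10},2h^{-10}]$, then
$[f]_h=0$.
\item[\rm(ii)] If the spatial Fourier transform of $f$ is supported in
$|\xi|\ge\nu$, where $\nu\ge0$, then
$[f]_h\le Ce^{-h^{10}\nu^2}\|f\|_{L^1L^2}$.
\item[\rm(iii)] If $f$ is integrable and $\iint f=0$, then for every
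$(t_0,x_0)$,
\[
[f]_h\le h^{-C}\iint|(t-t_0,x-x_0)|\,|f|\,dx\,dt .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (ii) are immediate. For $|p|\le h^{-10}$, the operator
$e^{h^{10}\Delta}\Pi_p$ is the convolution with a kernel $\mathcal K$
such that $\|\nabla_{t,x}\mathcal K\|_{L^1L^2}\le h^{-C}$. To get (iii),
subtract $\mathcal K(\cdot-t_0,\cdot-x_0)\iint f$ from $\mathcal K*f$
and use Minkowski's inequality.
\end{proof}

Our wave packets are built from one profile. Let $\hat\phi_0\ge0$ be a
nonzero radial function of Gevrey class $2$ supported in $B_{1/2}$, and
let $\phi=\phi_0^2$. Then $\phi$ is radial, $\phi\ge0$, $\phi(0)>0$, and
$\hat\phi$ is of Gevrey class $2$ with support in $B_1$. Put
$\Phi(s,\cdot)=e^{is\Delta}\phi$.

\begin{lemma}\label{lm-prof}
There is $C_*>0$ such that, for $|\alpha|\le2n+1$,
\[
|\partial_y^\alpha\Phi(s,y)|\le C(1+|s|)^{-n/2}\ \text{ everywhere},
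\qquad
|\partial_y^\alpha\Phi(s,y)|\le Ce^{-c|y|^{1/2}}\ \text{ if }|y|\ge C_*|s|.
\]
\end{lemma}

\begin{proof}
The first bound is the dispersive estimate. Let $N\ge1$. Cauchy's
estimate on discs of radius $N/(N+|s|)$ gives
$|\partial_{\xi_a}^le^{-is|\xi|^2}|\le e^{3N}(N+|s|)^l$ for $|\xi|\le1$
and $l\le N$. Also
$|\partial_{\xi_a}^l(\xi^\alpha\hat\phi)|\le C^{l+1}N^{2l}$. Integrate
by parts $N$ times in the Fourier integral for $\partial^\alpha_y\Phi$,
in the variable $\xi_a$ for which $|y_a|$ is largest. This yields
$|y|^N|\partial_y^\alpha\Phi|\le C_1^{N+1}(N^2+|s|)^N$. Take
$C_*=2eC_1$ and $N=\lfloor(|y|/C_*)^{1/2}\rfloor$. If this integer is
zero, the first bound suffices.
\end{proof}

Finally, we need a pointwise identity. It is a deterministic form of
\cite[Lemma 2.1]{Lu}, with a term of order zero added to the multiplier.

\begin{lemma}\label{lm-id}
Let $\mu(x)$ be a smooth real vector field and $\psi(x)$ a smooth real
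function. Every smooth $v$ satisfies
\begin{equation}\label{id}
\begin{split}
&2\re\sum_{a,b}\partial_a\mu^b\,\partial_av\,\partial_b\bar v
+(\dv\mu-\psi)\big(\re(iv_t\bar v)-|\nabla v|^2\big)
-\tfrac12\Delta\psi\,|v|^2\\
&\qquad=-\re\big[Pv\,(2\mu\cdot\nabla\bar v+\psi\bar v)\big]
+\partial_t\re(iv\,\mu\cdot\nabla\bar v)+\dv\mathcal V,
\end{split}
\end{equation}
where
$\mathcal V=\big(\re(iv_t\bar v)-|\nabla v|^2\big)\mu
+\re\big[(2\mu\cdot\nabla\bar v+\psi\bar v)\nabla v\big]
-\frac12|v|^2\nabla\psi$.
\end{lemma}

\begin{proof}
Expand $\dv\mathcal V$ and use
$2\re(iv_t\,\mu\cdot\nabla\bar v)
=\partial_t\re(iv\,\mu\cdot\nabla\bar v)+\mu\cdot\nabla\re(iv_t\bar v)$.
\end{proof}

\section{A global Carleman estimate for the equation (\ref{adj})}

Let $\tau\ge1$, and let $\ell\in C^\infty(\R^n)$ be a nondecreasing
function of $|x|$ such that
\begin{equation}\label{weight}
\ell=0\ \text{ for }|x|\ge2,\qquad|\nabla\ell|\le\tau,\qquad
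|\Delta\ell|\le\tau^2 .
\end{equation}
Put $\theta=e^\ell\le1$. No convexity is required of $\ell$; the size of
the time frequency makes up for it.

\begin{theorem}\label{th-car}
There is $C_0\ge3$ with the following property. If $|p|\ge C_0\tau^4$,
$G\in\mathscr G_p(2)$ and $z$ solves \eqref{adj}, then $v=\theta z$
satisfies
\begin{equation}\label{car}
\iint\jx^{-3}\big(|\nabla v|^2+|p|\,|v|^2\big)\,dx\,dt
\le C\Big(|p|^{1/2}\|z_-\|_{L^2}^2+\|\theta G\|_{L^2L^2}^2\Big).
\end{equation}
\end{theorem}

\begin{proof}
{\bf Step 1.} We collect some properties of $z$. The map $G\mapsto z$
commutes with convolutions in time, so $\spec z\subset[p-2,p+2]$. All
derivatives of $z(t)$ decay rapidly in $L^2$ as $t\to+\infty$, and those
of $z(t)-ie^{it\Delta}z_-$ do so as $t\to-\infty$. The function
$\hat z_-$ is smooth and supported in $||\xi|^2-p|\le2$. Thus $z_-=0$ if
$p<0$. If $p>0$, then $|\xi|\ge1$ on this support, and by nonstationary
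phase $e^{it\Delta}z_-$ and its derivatives decay rapidly in the region
$|x|\le|t|$. In both cases $\jx^{-3/2}\partial^\alpha_{t,x}z\in L^2L^2$
for all $\alpha$, which justifies the integrations below. Moreover,
\begin{equation}\label{conj}
Pv=\theta G+2\nabla\ell\cdot\nabla v+(\Delta\ell-|\nabla\ell|^2)v .
\end{equation}

{\bf Step 2.} Let $p>0$. In Lemma \ref{lm-id} take $\mu=x/\jx$ and
$\psi=(n-1)/\jx$. Then
\[
(\partial_a\mu^b)_{a,b}\ge\jx^{-3}I,\qquad\dv\mu-\psi=\jx^{-3},\qquad
|\Delta\psi|\le C\jx^{-3}.
\]
By Plancherel's theorem in $t$,
$\int\re(iv_t\bar v)\,dt\ge(p-2)\int|v|^2dt$. So the integral of the
left-hand side of \eqref{id} is at least
\begin{equation}\label{low}
\iint\jx^{-3}\big(|\nabla v|^2+(p-C)|v|^2\big)\,dx\,dt .
\end{equation}
Both $\nabla\ell$ and $\mu$ are nonnegative multiples of $x$. Hence
$\re[(\nabla\ell\cdot\nabla v)(\mu\cdot\nabla\bar v)]\ge0$, and
\eqref{conj} gives
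\[
-\re\big[Pv\,(2\mu\cdot\nabla\bar v+\psi\bar v)\big]
\le C\,\mathbf 1_{B_2}\big(\theta|G|+\tau^2|v|\big)
\big(|\nabla v|+|v|\big).
\]
The right-hand side is at most
$\jx^{-3}(\frac12|\nabla v|^2+C\tau^4|v|^2)+C\theta^2|G|^2$. The term
$\dv\mathcal V$ in \eqref{id} integrates to zero. The time derivative
contributes at most
\[
\limsup_{t\to-\infty}\|v(t)\|_{L^2}\|\nabla v(t)\|_{L^2}
\le C(p^{1/2}+\tau)\|z_-\|_{L^2}^2 .
\]
Comparison with \eqref{low} proves \eqref{car} if $C_0$ is large.

{\bf Step 3.} Let $p<0$. Multiply \eqref{conj} by $-\bar v$, take the
real part and integrate. We get
\[
\iint\big(|\nabla v|^2+(|p|-2)|v|^2\big)
\le\iint\big(\theta|G||v|+\tau^2|v|^2\big),
\]
and \eqref{car} follows again.
\end{proof}

\section{Proofs of Theorems \ref{th-obs} and \ref{th-ctrl}}

\begin{proof}[Proof of Theorem \ref{th-obs}]
Put $L=|p|^{1/10}$, so that $L>1/h$. Choose $\ell$ equal to $-L$ in
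$B_{\rho+h/2}$ and to $0$ outside $B_{\rho+3h/4}$, satisfying
\eqref{weight} with $\tau=CL/h\le C|p|^{1/5}$. If $h_0$ is small, then
$|p|\ge C_0\tau^4$ and Theorem \ref{th-car} applies.

Let $0\le\eta\le1$ be smooth, equal to $0$ in $B_{\rho+3h/4}$ and to $1$
outside $B_{\rho+h}$, with $|\nabla\eta|\le C/h$. Then $\eta G=0$, and
$v=z$ on the support of $\eta$. Therefore
\[
\Big|\frac d{dt}\int\eta|z|^2dx\Big|
=2\Big|\im\int\bar z\,\nabla\eta\cdot\nabla z\,dx\Big|
\le\frac C{h|p|^{1/2}}\int_{B_2}\big(|\nabla v|^2+|p||v|^2\big)dx .
\]
Integrate from $t$ to $+\infty$ and use \eqref{car}, in which
$\theta G=e^{-L}G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-ctrl}]
Let $\zeta(x)$ be smooth, equal to $0$ in $B_\rho$ and to $1$ outside
$B_{\rho+h/4}$, with $|\partial^\alpha\zeta|\le C_\alpha h^{-|\alpha|}$.
Put $f_p=\Pi_pf$. We shall find a solution of $Pw_p=f_p$ which depends
linearly on $f_p$ and has time spectrum in $[p-2,p+2]$. We then set
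\begin{equation}\label{ER}
Ef=\sum_p\zeta w_p,\qquad Rf=\sum_p[\Delta,\zeta]w_p .
\end{equation}
Since $\zeta f_p=f_p$, properties (i) and (ii) will hold. It remains to
choose $w_p$ and prove (iii).

{\bf Step 1.} Let $|p|>h^{-10}$, $L=|p|^{1/10}$ and
$G\in\mathscr G_p(\rho+h/2)$. We write $\langle\cdot,\cdot\rangle$ for
the inner products of $L^2(\R^{1+n})$ and $L^2(\R^n)$. On functions in
$L^1\mathcal B$ with spectrum in $[p-1,p+1]$, the operator $i\partial_t$
has an inverse of norm at most $C/|p|$, which is a convolution in time.
The function $(i\partial_t)^{-1}f_p$ vanishes on the support of $G=Pz$.
So $\langle P(i\partial_t)^{-1}f_p,z\rangle=0$, that is,
$\langle f_p,z\rangle=\langle-\Delta(i\partial_t)^{-1}f_p,z\rangle$.
Using this $n$ times, and then \eqref{obs}, we find
\[
|\langle f_p,z\rangle|\le Ch^{-1/2}|p|^{-n}\|f_p\|_{Y_0}
\big(\|z_-\|_{L^2}+e^{-L}\|G\|_{L^2L^2}\big).
\]
Apply the Riesz representation theorem in the closure of the set of
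pairs $(z_-,e^{-L}G)$ in $L^2\times L^2L^2$. It gives a unique pair
$(\varphi,\gamma)$ in this closure, linear in $f_p$, such that
\[
\langle f_p,z\rangle=\langle\varphi,z_-\rangle
+e^{-L}\langle\gamma,G\rangle\ \text{ for all such }G,\qquad
\|\varphi\|_{L^2}+\|\gamma\|_{L^2L^2}
\le Ch^{-1/2}|p|^{-n}\|f_p\|_{Y_0}.
\]
Define
\[
w_p=\tilde\Pi_p\big(Df_p-e^{it\Delta}\varphi\big)
=Df_p-e^{it\Delta}\tilde\beta(-\Delta-p)\varphi .
\]
Then $Pw_p=f_p$, and $\|w_p\|_{X_0}\le Ch^{-1/2}\|f_p\|_{Y_0}$ by
\eqref{str}. Fubini's theorem gives
$\langle Df_p,G\rangle=\langle f_p,z\rangle$ and
$\langle e^{it\Delta}\varphi,G\rangle=\langle\varphi,z_-\rangle$. Taking
$G=\tilde\Pi_pG_0$ with $G_0\in C_c^\infty(\R\times B_{\rho+h/2})$, we
conclude that
\[
w_p=e^{-L}\tilde\Pi_p\gamma\quad\text{in }\R\times B_{\rho+h/2}.
\]
In this cylinder $\Delta^lw_p=(-i\partial_t)^lw_p$ for all $l$. Interior
elliptic estimates and \eqref{bern} therefore bound the norm of $w_p$ in
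$L^sC^{2n+1}(\overline{B_{\rho+h/4}})$, $2\le s\le\infty$, by
$(|p|/h)^Ce^{-L}\|f_p\|_{Y_0}$. Since $|p|=L^{10}$ and $L>1/h$, it
follows that
\begin{equation}\label{Rhigh}
\|[\Delta,\zeta]w_p\|_{X_0}\le Ce^{-1/(2h)}\|f_p\|_{Y_0}.
\end{equation}

{\bf Step 2.} Let $|p|\le h^{-10}$, and take $w_p=Df_p$, so that
$\|w_p\|_{X_0}\le C\|f_p\|_{Y_0}$. For $0\le s\le s_0=2h^{10}$ put
\[
S_s=e^{s\Delta}\beta_s(i\partial_t),\qquad
\beta_s(\omega)=e^{s\omega}\tilde\beta(\omega-p).
\]
The kernels of the operators $\beta_s(i\partial_t)$ are uniformly
bounded in $L^1(\R)$. We have $S_0w_p=w_p$ and
$\partial_sS_sw_p=S_sf_p$. Hence
\[
w_p=DS_{s_0}f_p-\int_0^{s_0}S_sf_p\,ds .
\]
For the first term we use \eqref{str} with one more derivative, and
$\|S_{s_0}f_p\|_{L^1H^{2n+1}}\le h^{-C}[f]_h$. For the second, note that
$f_p$ is supported at distance at least $3h/4$ from $B_{\rho+h/4}$. For
$0<s\le s_0$, the heat kernel and its derivatives of order at most
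$2n+1$ have norm at most $Cs^{-C}e^{-ch^2/s}\le Ce^{-2/h}$ in
$L^2(|x|\ge3h/4)$. Together with \eqref{bern}, this gives
\begin{equation}\label{Rlow}
\|[\Delta,\zeta]w_p\|_{X_0}\le h^{-C}[f]_h+Ce^{-1/h}\|f_p\|_{Y_0}.
\end{equation}

{\bf Step 3.} The norm in $X$ of the $p$-th term of either series in
\eqref{ER} is at most $C\varpi(p)$ times its norm in $X_0$. Also
$\sum_{|p|\le h^{-10}}\varpi(p)\le e^{C\log^2h}$. Summing the bounds for
$w_p$, and then \eqref{Rhigh} and \eqref{Rlow}, we obtain (iii).
\end{proof}

\section{Proof of Theorem \ref{th-main}}

Passing from $u(t,x)$ to $u(r^2t,rx)$ changes only $T$ and the
coefficients of $F$. So we may assume $r=1$. Put
$F_l(u)=\kappa_l|u|^{2l}u$, with $\kappa_l=0$ for $l>M$. If
$\kappa_1\ne0$, let $m=2$. Otherwise let $m$ be the least index with
$\kappa_m\ne0$. In both cases $m\ge2$ and, with $d=2m+1$,
\begin{equation}\label{Fsplit}
F=F_1+F_m+(\text{terms of degree at least }d+2).
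\end{equation}
When $\kappa_1=0$, all the expressions below that contain $\kappa_1$ or
$F_1$ are zero.

For each large integer $j$, called a \emph{level}, put
\[
\rho_j=1+\frac1j,\qquad
h_j=\frac{\rho_j-\rho_{j+1}}2=\frac1{2j(j+1)},\qquad
\sigma_j=e^{-\log^3j},\qquad\Lambda_j=e^{\log^4j}.
\]
The symbols $o(\cdot)$ and $O(\cdot)$ refer to $j\to\infty$ and are
uniform in all the other variables. A quantity is \emph{negligible} if
it is $O(e^{-Nj})$ for every $N$. The number $\sigma_j^{-1}$ grows
faster than any power of $j$, and
\begin{equation}\label{scales}
\begin{gathered}
e^{C\log^2h_j}=\sigma_j^{-o(1)},\qquad
\sigma_j^{-1}=\Lambda_j^{o(1)},\qquad
e^{C\log^2\Lambda_j}=e^{o(j)},\\
\Lambda_{j'}=\Lambda_j^{1+o(1)}\quad\text{for }j-1\le j'\le8j .
\end{gathered}
\end{equation}
Let $E_j$ and $R_j$ be given by Theorem \ref{th-ctrl} with
$\rho=\rho_{j+1}$ and $h=h_j$. They act on sources that vanish for
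$|x|<\rho_j-h_j$. Write $[\,\cdot\,]_j=[\,\cdot\,]_{h_j}$. Let
$\zeta_j(x)$ be smooth and real, equal to $0$ in $B_{\rho_j-h_j}$ and to
$1$ outside $B_{\rho_j-h_j/2}$, with
$|\partial^\alpha\zeta_j|\le C_\alpha h_j^{-|\alpha|}$.

The argument has five steps.

\medskip
{\bf Step 1. The wave packets.}
Partition $[-T-1,T+1]\times\{\rho_j\le|x|\le2\}$ into at most
$C\sigma_j^{-n-1}$ nonempty Borel sets $K_\iota$, $\iota\in I_j$, of
diameter at most $\sigma_j$. The index sets $I_j$ are taken disjoint.
For $\iota\in I_j$, pick $(t_\iota,x_\iota)\in K_\iota$ and a unit vector
$\mathbf e\perp x_\iota$; this is possible because $n\ge2$. Put
$\mathbf e'=x_\iota/|x_\iota|$. A number
$\lambda_\iota\in[\Lambda_j,2\Lambda_j]$ will be chosen in Step 2. When
$\iota$ is fixed we write $h,\sigma,\lambda$ for
$h_j,\sigma_j,\lambda_\iota$. The vectors
\[
k_1=(m-1)\mathbf e+h\mathbf e',\qquad
k_2=(m+1)\mathbf e+h\mathbf e',\qquad k_3=2m\,\mathbf e
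\]
have lengths and mutual distances at least $1$, and they satisfy
\begin{equation}\label{res}
mk_1-mk_2+k_3=0,\qquad m|k_1|^2-m|k_2|^2+|k_3|^2=0 .
\end{equation}
For $l=1,2,3$ define $a_l=a_{\iota,l}$ and $b_l=b_{\iota,l}$ by
\[
a_l(t_\iota+t,x_\iota+x)=e^{i(\lambda k_l\cdot x-\lambda^2|k_l|^2t)}\,
\Phi\Big(\frac t{\sigma^2},\frac{x-2\lambda k_lt}\sigma\Big),
\qquad b_l=\zeta_ja_l .
\]
By Galilean invariance $Pa_l=0$. The spatial Fourier transform of $a_l$
is supported in $|\xi-\lambda k_l|\le1/\sigma$. Hence, with
$\omega_{\iota,l}=\lambda^2|k_l|^2$,
\begin{equation}\label{band}
\spec b_l\subset\spec a_l\subset
\{\omega:|\omega-\omega_{\iota,l}|\le C\Lambda_j/\sigma_j\}.
\end{equation}

\begin{lemma}\label{lm-pack}
We have $\|a_l\|_X+\|b_l\|_X\le e^{o(j)}$. The norms $\|a_l-b_l\|_X$ and
$\|Pb_l\|_Y$ are negligible.
\end{lemma}

\begin{proof}
By \eqref{band}, \eqref{scales} and Lemma \ref{lm-alg}, it suffices to
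work in $X_0$ and $Y_0$. By \eqref{str},
$\|a_l\|_{X_0}\le C\lambda^{2n}$.

At time $t_\iota+t$ the packet is centred at
$x(t)=x_\iota+sk_l/|k_l|$, where $s=2\lambda|k_l|t$. Since
$|x_\iota\cdot k_l|\le2h$,
\[
|x(t)|^2\ge\rho_j^2-4h|s|+s^2\ge\rho_j^2-8h^2+s^2/2 .
\]
For $|x|\le\rho_j-h/2$ and large $j$ it follows that
\[
|x-x(t)|\ge\frac{|x(t)|^2-|x|^2}{|x(t)|+|x|}
\ge\frac{h+s^2}{2(4+|s|)}\ge ch(1+\lambda|t|).
\]
As $h\lambda\sigma\to\infty$, the second bound of Lemma \ref{lm-prof}
applies at these points. So the spatial derivatives of $a_l$ of order at
most $2n+1$ are bounded there by
\[
C\lambda^{2n+1}\exp\big(-c(h/\sigma)^{1/2}(1+|t|)^{1/2}\big).
\]
Both $a_l-b_l=(1-\zeta_j)a_l$ and $Pb_l=[\Delta,\zeta_j]a_l$ are
supported in this set of points, and $h/\sigma$ grows faster than any
power of $j$. The lemma follows.
\end{proof}

\medskip
{\bf Step 2. The choice of the frequencies.}
Consider families $\nu=(\nu_{\iota,l})$ of integers with
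$0<\sum|\nu_{\iota,l}|\le d$. Call $\nu$ \emph{exceptional} if
$(\nu_{\iota,1},\nu_{\iota,2},\nu_{\iota,3})=\pm(m,-m,1)$ for some
$\iota$. Its other entries are then zero.

\begin{lemma}\label{lm-nonres}
The numbers $\lambda_\iota$ of all large levels can be chosen so that
every $\nu$ which is not exceptional satisfies
\[
\Big|\sum_{\iota,l}\nu_{\iota,l}\,\omega_{\iota,l}\Big|\ge\Lambda_j^{3/2},
\]
where $j$ is the largest level at which $\nu$ has a nonzero entry.
\end{lemma}

\begin{proof}
List the indices in order of nondecreasing level and choose the
$\lambda_\iota$ one after another. Let $\iota\in I_j$ be the last index
at which a non-exceptional $\nu$ is nonzero, with entries
$\nu_1,\nu_2,\nu_3$. The coefficient of $\lambda_\iota^2$ in the sum is
\[
N+(\nu_1+\nu_2)h_j^2,\qquad
N=(m-1)^2\nu_1+(m+1)^2\nu_2+4m^2\nu_3\in\Z .
\]
If $N=\nu_1+\nu_2=0$, then $(\nu_1,\nu_2,\nu_3)=\nu_3(m,-m,1)$, which is
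excluded. So for large $j$ the coefficient has modulus at least $h_j^2$,
and $\nu$ forbids an interval of values of $\lambda_\iota^2$ of length at
most $2h_j^{-2}\Lambda_j^{3/2}$. There are at most
$(Cj\sigma_j^{-n-1})^d$ such families $\nu$. By \eqref{scales} the
forbidden intervals have total length at most $\Lambda_j^{3/2+o(1)}$, so
they do not cover $[\Lambda_j^2,4\Lambda_j^2]$.
\end{proof}

\medskip
{\bf Step 3. A collision acts as a point source.}
For $\iota\in I_j$ define
\begin{equation}\label{Qdef}
\begin{split}
\cQ_\iota=(m+1)\kappa_m\,b_1^m\bar b_2^mb_3
+\kappa_1^2\Big(&2b_3\bar b_2\,E_j(b_1^2\bar b_2)
+4b_1\bar b_2\,E_j(b_1b_3\bar b_2)\\
&+2b_1b_3\,\overline{E_j(b_2^2\bar b_1)}
+b_1^2\,\overline{E_j(b_2^2\bar b_3)}\Big).
\end{split}
\end{equation}
To see where this comes from, let $U=b_1+b_2+c\,b_3$ with
$c\in\mathbb C$, and write $F_1'(U)W=\kappa_1(2|U|^2W+U^2\overline W)$.
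Expand $F_m(U)+F_1'(U)E_jF_1(U)$, and regard a bar over $E_j(\cdot)$ as
conjugating its three factors. Then $c\,\cQ_\iota$ is the sum of the
terms in which $b_1$ and $\bar b_2$ occur $m$ times each and $b_3$ occurs
once.

\begin{lemma}\label{lm-coll}
There is $\mathfrak m_\iota\in\mathbb C$ with
$|\mathfrak m_\iota|^{-1}\le e^{o(j)}$ such that every bounded
measurable $g$ which vanishes outside $K_\iota$ satisfies
\[
\Big[\Big(\mathfrak m_\iota^{-1}\iint g\Big)\cQ_\iota-g\Big]_j
\le h_j^{-C}\sigma_j\iint|g| .
\]
\end{lemma}

\begin{proof}
We first study $A=a_1^m\bar a_2^ma_3$. Use the variables
$t=t_\iota+\sigma s/\lambda$ and $x=x_\iota+\sigma y$. Up to its phase,
$a_l$ equals $\Phi(s/(\lambda\sigma),y-2k_ls)$. For $l\ne l'$ we have
\[
\max\big(|y-2k_ls|,|y-2k_{l'}s|\big)\ge c(|s|+|y|).
\]
Since $\lambda\sigma\to\infty$, Lemma \ref{lm-prof} gives
\begin{equation}\label{sep}
|a_la_{l'}|\le C\exp\big(-c(|s|+|y|)^{1/2}\big)\qquad(l\ne l').
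\end{equation}
By \eqref{res} the phases cancel in $A$. Because $\phi$ is radial,
$\iint A\,dy\,ds$ depends only on $h$ and $1/(\lambda\sigma)$. By
dominated convergence it tends to
\[
\iint\phi\big(y-2(m-1)s\mathbf e\big)^m\phi\big(y-2(m+1)s\mathbf e\big)^m
\phi\big(y-4ms\mathbf e\big)\,dy\,ds>0 .
\]
In the original variables we thus have, for large $j$,
\begin{equation}\label{Amom}
\Big|\iint A\Big|\ge\frac{c\,\sigma^{n+1}}\lambda,\qquad
\iint|(t-t_\iota,x-x_\iota)|\,|A|\le\frac{C\sigma^{n+2}}\lambda .
\end{equation}

Next we claim that
\begin{equation}\label{claim}
[\cQ_\iota-\Gamma A]_j\le C\sigma^{-1}\lambda^{-10/3},\qquad
\Gamma=(m+1)\kappa_m+\frac{\kappa_1^2}{\lambda^2}\,\frac{h^2}{2(1+h^2)} .
\end{equation}
By Lemmas \ref{lm-alg} and \ref{lm-pack}, $b_1^m\bar b_2^mb_3-A$ is
negligible in $Y$. This proves \eqref{claim} if $\kappa_1=0$. Suppose
then that $\kappa_1\ne0$, so that $m=2$. Each of the four terms in the
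parentheses of \eqref{Qdef} consists of a cubic and a quadratic monomial
in the $b_l$. Denote by $\mathcal M$ and $\mathcal N$ the same monomials
in the $a_l$. The phase of $\mathcal M$ is
$\lambda k\cdot x-\lambda^2\omega t$ up to a constant. The values of $k$,
in the basis $(\mathbf e,\mathbf e')$, and of $\omega$ are as follows.
\[
\begin{array}{c|c|c|c|c|c}
\text{coefficient}&\mathcal N&\mathcal M&k&\omega&\delta=\omega-|k|^2\\
\hline
2&a_3\bar a_2&a_1^2\bar a_2&(-1,h)&-7+h^2&-8\\
4&a_1\bar a_2&a_1a_3\bar a_2&(2,0)&8&4\\
2&a_1a_3&a_2^2\bar a_1&(5,h)&17+h^2&-8\\
1&a_1^2&a_2^2\bar a_3&(2,2h)&2+2h^2&-2-2h^2
\end{array}
\]
We have
\[
\frac2{-8}+\frac44+\frac2{-8}-\frac1{2+2h^2}=\frac{h^2}{2(1+h^2)} .
\]
Removing the cutoffs from the quadratic monomials causes a negligible
error in $Y$. So it is enough to show that
\[
Z=E_j(\zeta_j^3\mathcal M)-\frac{\mathcal M}{\lambda^2\delta}
\]
satisfies $[\mathcal NZ]_j\le C\sigma^{-1}\lambda^{-10/3}$ in the first
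two rows, and $[\mathcal N\overline Z]_j\le C\sigma^{-1}\lambda^{-10/3}$
in the last two.

The time spectra of $\mathcal M$ and $Z$ lie within $C\lambda/\sigma$ of
$\lambda^2\omega$, and the spatial frequencies of $\mathcal M$ lie within
$3/\sigma$ of $\lambda k$. Hence \eqref{bern} and \eqref{sep} give
\[
\|(P-\lambda^2\delta)\mathcal M\|_{L^3L^2}
\le C\lambda\sigma^{-1}\|\mathcal M\|_{L^3L^2}
\le C\sigma^{-1}\lambda^{2/3}.
\]
Since $|\omega|\ge2$, we have $[\zeta_j^3\mathcal M]_j=0$. By Theorem
\ref{th-ctrl}(iii), $R_j(\zeta_j^3\mathcal M)$ is negligible in $X$. So
is $(\zeta_j^3-1)\mathcal M$. Both are supported in $|x|\le2$, and are
therefore negligible in $L^3L^2$. From
\[
PZ=(\zeta_j^3-1)\mathcal M+R_j(\zeta_j^3\mathcal M)
-(\lambda^2\delta)^{-1}(P-\lambda^2\delta)\mathcal M
\]
we get $\|PZ\|_{L^3L^2}\le C\sigma^{-1}\lambda^{-4/3}$. Also
$\|Z\|_{L^\infty L^2}\le e^{o(j)}$.

Let $\Theta$ be the spatial Fourier projection onto
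$|\xi-\lambda k|\le\lambda/20$. As $|k|\le6$ and $|\delta|\ge2$, the
operator $\lambda^2\omega+\Delta$ is invertible on the range of $\Theta$,
with inverse of norm at most $\lambda^{-2}$. By \eqref{bern}, the
operator $i\partial_t-\lambda^2\omega$ has norm at most $C\lambda/\sigma$
on functions with the time spectrum of $Z$. Thus
\[
\Theta Z=\sum_{l\ge0}(-1)^l(\lambda^2\omega+\Delta)^{-l-1}
(i\partial_t-\lambda^2\omega)^l\,\Theta PZ
\]
in $L^\infty L^2$. The series also converges in $L^3L^2$, and it yields
$\|\Theta Z\|_{L^3L^2}\le C\sigma^{-1}\lambda^{-10/3}$.

The first bound of Lemma \ref{lm-prof} shows that $\mathcal N$ is
uniformly bounded in $L^1L^\infty$ and in $L^{3/2}L^\infty$. So
$\Theta Z$ contributes at most $C\sigma^{-1}\lambda^{-10/3}$. The spatial
frequencies of $\mathcal N$ lie within $2/\sigma$ of $-\lambda k$ in the
first two rows, and of $\lambda k$ in the last two. Therefore the product
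that contains $(1-\Theta)Z$ has spatial frequencies $|\xi|\ge\lambda/40$.
Its norm in $L^1L^2$ is at most $e^{o(j)}$, so its seminorm is negligible
by Lemma \ref{lm-semi}(ii). This proves \eqref{claim}.

At least one of $\kappa_1$ and $\kappa_m$ is nonzero. So
$|\Gamma|\ge ch^2\lambda^{-2}$ for large $j$. Put
$\mathfrak m_\iota=\Gamma\iint A$; then
$|\mathfrak m_\iota|\ge ch^2\sigma^{n+1}\lambda^{-3}$. The function to be
estimated equals
\[
\frac{\iint g}{\mathfrak m_\iota}\,(\cQ_\iota-\Gamma A)
+\Big(\frac{\iint g}{\iint A}\,A-g\Big).
\]
Apply \eqref{claim} to the first term, and Lemma \ref{lm-semi}(iii) with
\eqref{Amom} to the second. We obtain the bound
$(Ch^{-2}\sigma^{-n-2}\lambda^{-1/3}+h^{-C}\sigma)\iint|g|$. By
\eqref{scales}, this implies the lemma.
\end{proof}

\begin{remark}
For the cubic equation $\Gamma$ vanishes at $h=0$, when the collision is
one-dimensional. This agrees with the integrability of the cubic equation
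on the line (cf.\ \cite{ZS}), and it is the reason for tilting $k_1$ and
$k_2$.
\end{remark}

\medskip
{\bf Step 4. The fixed point.}
Let $J$ be large. Let $\mathscr Z$ be the space of sequences
$\mathbf z=(w_j,g_{j+1})_{j\ge J}$ in $X\times X$ such that $w_j$
vanishes for $|x|<\rho_{j+1}$, $g_{j+1}$ is supported in
$\rho_{j+1}\le|x|\le2$, and
\[
\|\mathbf z\|=\sup_{j\ge J}\max\big(e^{4j}\|w_j\|_X,\
e^{d(j+1)}\|g_{j+1}\|_X\big)<\infty .
\]
It is a Banach space. We set $g_J=w_{J-1}=W_{J-1}=0$. For
$\|\mathbf z\|\le1$ and $j\ge J$ define successively
\begin{gather*}
c_\iota=\frac{e^{dj}}{\mathfrak m_\iota}\iint_{K_\iota}\chi g_j
\quad(\iota\in I_j),\qquad
U_j=e^{-j}\sum_{\iota\in I_j}
\big(b_{\iota,1}+b_{\iota,2}+c_\iota b_{\iota,3}\big),\\
\cU_j=\sum_{j'=j}^{4j}U_{j'},\qquad
H_j=F_1(\cU_j)-F_1(\cU_j-U_j),\qquad W_j=E_jH_j,\\
V_j=\sum_{j'\ge j}\big(W_{j'-1}+w_{j'-1}+U_{j'}\big),\qquad
f_j=F(V_j)-F(V_{j+1})-H_j-PU_j-\chi g_j .
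\end{gather*}
The functions $U_j$, $g_j$ and $V_j-V_{j+1}$ vanish for
$|x|<\rho_j-h_j$. Hence so do $H_j$ and $f_j$, and the operators $E_j$
and $R_j$ apply to them. Put
\[
\mathscr T\mathbf z=\big(E_jf_j,\ R_j(H_j+f_j)\big)_{j\ge J}.
\]

\begin{lemma}\label{lm-fix}
The map $\mathscr T$ sends the closed unit ball of $\mathscr Z$ into the
ball of radius $\varepsilon_J$, where $\varepsilon_J\to0$ as
$J\to\infty$.
\end{lemma}

\begin{proof}
The conditions on the supports hold by Theorem \ref{th-ctrl}(i). We have
$\iint|\chi g_j|\le Ce^{-dj}$, so $|c_\iota|\le e^{o(j)}$. Lemmas
\ref{lm-alg} and \ref{lm-pack} and Theorem \ref{th-ctrl} then give
\begin{equation}\label{sizes}
\|U_j\|_X\le e^{-j+o(j)},\qquad\|H_j\|_Y+\|W_j\|_X\le e^{-3j+o(j)},
\end{equation}
and $\|PU_j\|_Y$ is negligible. Put $\cW_j=\sum_{j'=j-1}^{2j}W_{j'}$,
$\cU_j'=\cU_j-U_j$ and $\cW_j'=\cW_j-W_{j-1}$. Then $V_j-\cU_j-\cW_j$ and
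$V_{j+1}-\cU_j'-\cW_j'$ have norm at most $e^{-4j+o(j)}$ in $X$. Expand
$F$ by \eqref{Fsplit}, recalling that $d=5$ if $F_1\ne0$. We find
\begin{equation}\label{expand}
\|f_j-(Q_j-\chi g_j)\|_Y\le e^{-(d+1)j+o(j)},
\end{equation}
where
\[
Q_j=F_m(\cU_j)-F_m(\cU_j')+F_1'(\cU_j)\cW_j-F_1'(\cU_j')\cW_j' .
\]
In particular $\|f_j\|_Y\le e^{-dj+o(j)}$. As $d\ge5$, this gives
$\|E_jf_j\|_X=o(e^{-4j})$.

To estimate the second component we examine time spectra. Expand $H_j$
and $Q_j$ in the packets $b_{\iota,l}$. Each monomial of $H_{j'}$ contains
a packet of level $j'$, so $E_{j'}$ may be applied term by term. We obtain
finitely many terms. Each has three or $d$ factors, of levels between
$j-1$ and $8j$, and possibly an operator $E_{j'}$ acting on three of
them. For a given term let $\nu_{\iota,l}$ be the number of occurrences
of $b_{\iota,l}$ minus the number of occurrences of $\bar b_{\iota,l}$.
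Then $\sum\nu_{\iota,l}=1$ and $\sum|\nu_{\iota,l}|\le d$.

By \eqref{band}, Theorem \ref{th-ctrl}(ii) and \eqref{scales}, the time
spectrum of the term lies within $\Lambda_j^{1+o(1)}$ of
$\sum\nu_{\iota,l}\omega_{\iota,l}$. Unless $\nu$ is exceptional, this
number has modulus at least $\Lambda_{j-1}^{3/2}$ by Lemma
\ref{lm-nonres}. The seminorm $[\,\cdot\,]_j$ of the term is then zero, by
Lemma \ref{lm-semi}(i). In particular $[H_j]_j=0$.

In an exceptional term all the factors carry the same index $\iota$, and
the entries of $\nu$ are $(m,-m,1)$. After cancellation, every term of
$Q_j$ has a factor from $U_j$ or from $W_{j-1}$. In the latter case it
contains a packet of level $j-1$ and two packets of level at least $j$,
so it is not exceptional. Thus only indices $\iota\in I_j$ give
exceptional terms. As explained after \eqref{Qdef}, these add up to
$e^{-dj}\sum_{\iota\in I_j}c_\iota\cQ_\iota$. Applying Lemma
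\ref{lm-coll} to each function $\mathbf 1_{K_\iota}\chi g_j$, we get
\[
[Q_j-\chi g_j]_j\le h_j^{-C}\sigma_j\iint|\chi g_j|
\le h_j^{-C}\sigma_je^{-dj}.
\]
Now \eqref{expand}, Theorem \ref{th-ctrl}(iii) and \eqref{scales} give
\[
\|R_j(H_j+f_j)\|_X
\le e^{C\log^2h_j}\big(\sigma_je^{-dj}+e^{-(d+1)j+o(j)}\big)+Ce^{-j^2}
=o\big(e^{-d(j+1)}\big).
\]
All these bounds are uniform in $J\le j$ and in $\mathbf z$. This proves
the lemma.
\end{proof}

We deduce that $\mathscr T$ is a contraction. Suppose that
$\mathbf z+s\mathbf z'$ lies in the unit ball for $-1\le s\le1$. Then
$U_j$ is affine in $s$, while $W_j$ and $V_j$ are polynomials in $s$ of
degree at most $3$. So each component of
$\mathscr T(\mathbf z+s\mathbf z')$ is an $X$-valued polynomial of degree
at most $N=3(2M+1)$. Markov's inequality says that such a polynomial
$\pi$ satisfies $\sup_{[-1,1]}\|\pi'\|\le N^2\sup_{[-1,1]}\|\pi\|$. Given
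distinct $\mathbf z_1,\mathbf z_2$ of norm at most $1/3$, apply this with
$\mathbf z=\mathbf z_1$ and
$\mathbf z'=\frac23(\mathbf z_2-\mathbf z_1)/\|\mathbf z_2-\mathbf z_1\|$.
We obtain
\[
\|\mathscr T\mathbf z_2-\mathscr T\mathbf z_1\|
\le\tfrac32N^2\varepsilon_J\|\mathbf z_2-\mathbf z_1\| .
\]
Hence, for every large $J$, the map $\mathscr T$ has a fixed point of norm
at most $1/3$.

\medskip
{\bf Step 5. Conclusion.}
At the fixed point, put
\[
u=V_J=\sum_{j\ge J}(U_j+W_j+w_j).
\]
Every term vanishes in $\R\times B_1$, and $\|u\|_X\le e^{-J+o(J)}$ by
\eqref{sizes}. Since $W_j+w_j=E_j(H_j+f_j)$ and $g_{j+1}=R_j(H_j+f_j)$,
Theorem \ref{th-ctrl}(i) gives
\[
P(U_j+W_j+w_j)=F(V_j)-F(V_{j+1})-\chi g_j+g_{j+1}.
\]
Sum over $j\ge J$, using $g_J=0$ and $\|V_j\|_X\to0$. The result is
\[
Pu=F(u)+(1-\chi)\sum_{j>J}g_j .
\]
As $\chi=1$ on $[-T,T]$, the function $u$ solves \eqref{nls}.

By Lemma \ref{lm-alg}, $u$ belongs to $C^\infty([-T,T];H^{2n})$, and it
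tends to zero in this space as $J\to\infty$. On $[-T,T]$ we have
$(1-\Delta)u=u+iu_t-F(u)$, and $H^s$ is an algebra for $s\ge2n$. By
induction, the same two statements hold in $C^\infty([-T,T];H^s)$ for
every $s$.

It remains to check that $u\ne0$. By \eqref{sizes} and Lemma
\ref{lm-pack}, $u(0)$ differs from
\[
\sum_{j=J}^{4J}e^{-j}\sum_{\iota\in I_j}
\big(a_{\iota,1}+a_{\iota,2}+c_\iota a_{\iota,3}\big)(0)
\]
by at most $e^{-3J+o(J)}$ in $L^2$. By Lemma \ref{lm-nonres}, the
frequencies $\omega_{\iota,l}$ in this sum are at least $\Lambda_J^{3/2}$
apart. On the Fourier support of $a_{\iota,l}(0)$ we have
$||\xi|^2-\omega_{\iota,l}|\le\Lambda_J^{1+o(1)}$. So these packets are
mutually orthogonal, and
\[
\|u(0)\|_{L^2}\ge e^{-J}\sigma_J^{n/2}\|\phi\|_{L^2}-e^{-3J+o(J)}>0
\]
for large $J$. By conservation of mass, $u(t)\ne0$ for all $t\in[-T,T]$.
This completes the proof of Theorem \ref{th-main}.\qed

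\section{Further comments and open problems}

Theorem \ref{th-main} leaves the following questions unanswered.

\begin{itemize}
\item {\bf Vanishing for all time}

Our solutions are small, so they extend to global ones, but we prove that
they vanish in the ball only for $|t|\le T$. We do not know whether a
nonzero solution of finite energy can vanish in $\R\times B_r$. Theorem
\ref{th-ctrl} is global in time. However, each collision costs mass, and
one would need enough decay of $Rf$ as $|t|\to\infty$ to pay for
collisions at all times.

\item {\bf Compact manifolds}

We use the fact that a packet passes the ball once and then escapes to
infinity. On a compact manifold it comes back. On a square torus, small
smooth solutions do have unique continuation from any open set, by
perturbation of the linear observability estimate \cite{Jaffard}. It
would be interesting to know whether the hypothesis of \cite{DGL} can fail
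for a small cap on a sphere.

\item {\bf Regularity and decay}

By \cite{FLL}, a nonzero solution that vanishes in a cylinder cannot be
of Gevrey class $2$ in time. We have obtained only $C^\infty$ regularity,
and no decay in $x$ beyond membership in $H^\infty$. The exact regularity,
and the exact rate of decay, that restore unique continuation for
\eqref{nls} remain to be found.

\item {\bf Semilinear wave equations}

The same question can be asked for $u_{tt}-\Delta u+u^3=0$ and a timelike
cylinder. The present method would require a resonant collision of almost
tangential light rays whose coefficient, the analogue of $\Gamma$ in
\eqref{claim}, is not zero. We have not carried this out.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{AS} A.~A. Agrachev and A.~V. Sarychev, Navier--Stokes equations:
controllability by means of low modes forcing, {\it J. Math. Fluid Mech.}
7 (2005), 108--152.

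\bibitem{AB} S. Alinhac and M.~S. Baouendi, A non uniqueness result for
operators of principal type, {\it Math. Z.} 220 (1995), 561--568.

\bibitem{Bourgain} J. Bourgain, On the compactness of the support of
solutions of dispersive equations, {\it Int. Math. Res. Not.} (1997),
no.~9, 437--447.

\bibitem{Cazenave} T. Cazenave, {\it Semilinear Schr\"odinger Equations},
Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem{Christ} M. Christ, Nonuniqueness of weak solutions of the
nonlinear Schr\"odinger equation, preprint, 2005.

\bibitem{Datchev} K. Datchev, Quantitative limiting absorption principle
in the semiclassical limit, {\it Geom. Funct. Anal.} 24 (2014), 740--747.

\bibitem{DGL} B. Dehman, P. G\'erard and G. Lebeau, Stabilization and
control for the nonlinear Schr\"odinger equation on a compact surface,
{\it Math. Z.} 254 (2006), 729--749.

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi, Dissipative continuous
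Euler flows, {\it Invent. Math.} 193 (2013), 377--407.

\bibitem{FLL} S. Filippas, C. Laurent and M. L\'eautaud, Unique
continuation for Schr\"odinger operators with partially Gevrey
coefficients, preprint, 2024.

\bibitem{GT} B. Gr\'ebert and L. Thomann, Resonant dynamics for the
quintic nonlinear Schr\"odinger equation, {\it Ann. Inst. H. Poincar\'e
Anal. Non Lin\'eaire} 29 (2012), 455--477.

\bibitem{IK} A.~D. Ionescu and C.~E. Kenig, $L^p$ Carleman inequalities
and uniqueness of solutions of nonlinear Schr\"odinger equations,
{\it Acta Math.} 193 (2004), 193--239.

\bibitem{Isakov} V. Isakov, Carleman type estimates in an anisotropic case
and applications, {\it J. Differential Equations} 105 (1993), 217--238.

\bibitem{Isakov2} V. Isakov, Increasing stability for near field from the
scattering amplitude, {\it Contemp. Math.} 640 (2015), 59--70.

\bibitem{Jaffard} S. Jaffard, Contr\^ole interne exact des vibrations
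d'une plaque rectangulaire, {\it Portugal. Math.} 47 (1990), 423--429.

\bibitem{KPV} C.~E. Kenig, G. Ponce and L. Vega, On unique continuation
for nonlinear Schr\"odinger equations, {\it Comm. Pure Appl. Math.} 56
(2003), 1247--1262.

\bibitem{KLU} Y. Kurylev, M. Lassas and G. Uhlmann, Inverse problems for
Lorentzian manifolds and non-linear hyperbolic equations, {\it Invent.
Math.} 212 (2018), 781--857.

\bibitem{LZ} R. Lascar and C. Zuily, Unicit\'e et non unicit\'e du
probl\`eme de Cauchy pour une classe d'op\'erateurs diff\'erentiels \`a
caract\'eristiques doubles, {\it Duke Math. J.} 49 (1982), 137--162.

\bibitem{Laurent} C. Laurent, Internal control of the Schr\"odinger
equation, {\it Math. Control Relat. Fields} 4 (2014), 161--186.

\bibitem{Loyola} C. Loyola, Unique continuation and stabilization for
nonlinear Schr\"odinger equations under the geometric control condition,
preprint, 2025.

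\bibitem{Lu} Q. L\"u, Exact controllability for stochastic Schr\"odinger
equations, {\it J. Differential Equations} 255 (2013), 2484--2504.

\bibitem{Metivier} G. M\'etivier, Counterexamples to Holmgren's uniqueness
for analytic non linear Cauchy problems, {\it Invent. Math.} 112 (1993),
217--222.

\bibitem{RZ} L. Robbiano and C. Zuily, Uniqueness in the Cauchy problem
for operators with partially holomorphic coefficients, {\it Invent. Math.}
131 (1998), 493--539.

\bibitem{Tataru} D. Tataru, Unique continuation for solutions to PDE's;
between H\"ormander's theorem and Holmgren's theorem, {\it Comm. Partial
Differential Equations} 20 (1995), 855--884.

\bibitem{ZS} V.~E. Zakharov and E.~I. Schulman, Degenerative dispersion
laws, motion invariants and kinetic equations, {\it Phys. D} 1 (1980),
192--202.

\bibitem{Zhang} B.-Y. Zhang, Unique continuation properties of the
nonlinear Schr\"odinger equation, {\it Proc. Roy. Soc. Edinburgh Sect. A}
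127 (1997), 191--205.

\end{thebibliography}

\end{document}
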